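\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newenvironment{preview}[1]{\par\medskip\noindent\textbf{Theorem~\ref{#1}.}\itshape}{\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\x}{\mathbf x}

\title{\em Hyperbolization Holds for One Endomorphism and Fails for Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mutanguha proved that irreducible nonsurjective endomorphisms of free groups have hyperbolic mapping tori, and later that Baumslag-Solitar subgroups are the only obstruction to hyperbolicity for ascending HNN extensions of free groups. We prove the latter for every endomorphism of every hyperbolic group. We then show that it fails with a second stable letter, even for two irreducible nonsurjective endomorphisms of a free group. The counterexample comes from a compact nonpositively curved square complex whose fundamental group is not hyperbolic and contains no $\Z^2$. In particular, the flat closing problem has a negative answer in dimension two.
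\end{abstract}
\maketitle

\section{Introduction}

Hyperbolic groups contain no Baumslag-Solitar groups $BS(m,n)=\langle c,u \mid uc^mu^{-1}=c^n\rangle$, $mn\neq0$, and a hyperbolization theorem says that in some class of groups there is no other obstruction. Thurston proved such a theorem for mapping tori of surface homeomorphisms and Brinkmann for automorphisms of free groups \cite{Bri}. Dahmani-Krishna-Mutanguha extended Brinkmann's work to automorphisms of all hyperbolic groups \cite{DKM}.

For nonsurjective maps, Mutanguha showed that an irreducible nonsurjective endomorphism of a free group always has a hyperbolic mapping torus \cite{Mut20}. He went on to prove hyperbolization for all ascending HNN extensions of free groups and for HNN extensions over free factors, and he proposed passing to torsion-free hyperbolic base groups \cite{Mut21}. Our first result does this for mapping tori, allowing both torsion and a kernel.

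\begin{preview}{one} Let $\phi$ be any endomorphism of a hyperbolic group $G$. The mapping torus $G*_\phi$ is hyperbolic if and only if it has no Baumslag-Solitar subgroups.
\end{preview}

The statement one would most like is hyperbolization for all finite graphs of finitely generated free groups. It would contain the theorems of \cite{Bri, Mut21}, and there is recent evidence for it: hyperbolization has been announced for one-relator groups \cite{OAI}, and Ajij proved that high powers of independent irreducible nonsurjective endomorphisms define a hyperbolic multiple HNN extension \cite{Ajij}. We show that the statement is false, already for nonpositively curved graphs of free groups.

\begin{preview}{square} There is a compact connected nonpositively curved VH square complex whose fundamental group is not hyperbolic and has no Baumslag-Solitar subgroups. In particular, its universal cover contains a flat plane but no periodic one.
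\end{preview}

This answers Gromov's flat closing problem \cite[\S6.B$_3$]{Gro} for square complexes. Italiano-Martelli-Migliorini found a non-hyperbolic group of finite type with no Baumslag-Solitar subgroups \cite{IMM}, and Martelli gave a locally CAT(0) example \cite{Mar}; these examples are four-dimensional. In dimension two, Kari-Papasoglu used a deterministic aperiodic tile set to produce a flat that is not a limit of periodic flats \cite{KP}; see also \cite{Wise}. The difficulty in excluding \emph{all} periodic flats is that a flat in a square complex may use mirror images of the tiles.

Our complex simulates itself at a larger scale, an idea we take from the fixed-point tile sets of Durand-Romashchenko-Shen \cite{DRS}. The new ingredient is a way of discarding information, in a pattern of overlapping rectangles, that keeps the complex finite and creates no mirror tori. As a consequence, the theorems of \cite{Mut20, Mut21} are sharp in two respects.

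\begin{preview}{two} There are finitely generated free groups $A$, $B$ with the following properties.
\begin{enumerate}
\item Some HNN extension of $B$ over a finitely generated subgroup is not hyperbolic and has no Baumslag-Solitar subgroups.
\item There are irreducible nonsurjective endomorphisms $\phi_1,\phi_2$ of $A$ such that
\[\langle A,t_1,t_2\mid t_i^{-1}xt_i=\phi_i(x),\ x\in A,\ i=1,2\rangle\]
is not hyperbolic and has no Baumslag-Solitar subgroups.
\end{enumerate}
\end{preview}

We do not treat HNN extensions of general hyperbolic groups over proper free factors, and our methods leave the following open.

\begin{prob} Can $\phi_1$ and $\phi_2$ be replaced by automorphisms in Theorem~\ref{two}? \end{prob}

\noindent\textbf{Outline:} Section~\ref{defs} collects definitions and the results we quote. Section~\ref{immersions} represents endomorphisms of free products by embeddings of trees, and Section~\ref{hyperbolic} proves Theorem~\ref{one}. Section~\ref{complex}, which is independent of these two, constructs the square complex. Section~\ref{fails} deduces Theorem~\ref{two}.

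\section{Definitions and Preliminary Results}\label{defs}

\begin{defn} The {\bf mapping torus} of $\phi:G\to G$ is $G*_\phi=\langle G,t\mid t^{-1}gt=\phi(g),\ g\in G\rangle$. An endomorphism of a free group is {\bf irreducible} if it preserves no nontrivial proper free factor system up to conjugacy.
\end{defn}

For injective $\phi$, the kernel of the $t$-exponent is the increasing union $\bigcup_i t^iGt^{-i}$. Intersecting subgroups with this kernel gives the following standard facts.

\begin{lem}\label{basic} Let $\phi:G\to G$ be injective.
\begin{enumerate}
\item $G*_{\phi^p}$ has finite index in $G*_\phi$ for $p\ge1$.
\item If $\phi(K)\le K\le G$, then $\langle K,t\rangle\cong K*_\phi$. This subgroup is everything if $\phi(G)\le K$, and has finite index if $[G:K]<\infty$.
\item If $c$ has infinite order and $\phi^p(c)$ is conjugate to $c^d$ with $p\ge 1$, then $G*_\phi$ contains $BS(1,d)$.
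\end{enumerate}
\end{lem}

\begin{thm}\label{quoted} The following groups are hyperbolic.
\begin{enumerate}
\item $G\rtimes\Z$, if $G$ is hyperbolic and $G\rtimes\Z$ contains no $\Z^2$ \cite[Corollary~5.3]{DKM}.
\item The fundamental group of a finite graph of torsion-free hyperbolic groups with cyclic edge groups, if it has no Baumslag-Solitar subgroups \cite{BF}.
\item A group acting cocompactly, with trivial edge stabilizers and hyperbolic vertex stabilizers, on a simply connected $2$-complex satisfying a linear isoperimetric inequality.
\item A finitely presented subgroup of a hyperbolic group of cohomological dimension at most two \cite{Ger}.
\item The mapping torus of an irreducible nonsurjective endomorphism of a free group of finite rank at least two \cite{Mut20}.
\end{enumerate}
\end{thm}

In (3) the $1$-skeleton is hyperbolic and fine, so the group is hyperbolic relative to the vertex stabilizers \cite{Bow}, and \cite[Corollary~2.41]{Osin} applies.

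\begin{thm}[Sela, Reinfeldt-Weidmann \cite{RW}; see {\cite[\S2.2]{And}}]\label{sela} Let $G$ be hyperbolic.
\begin{enumerate}
\item In a sequence of epimorphisms between finitely generated subgroups of $G$, all but finitely many are isomorphisms.
\item A one-ended finitely generated $A\le G$ has finitely many embeddings in $G$, up to conjugation in $G$ and precomposition with the modular group $\mathrm{Mod}(A)$.
\end{enumerate}
\end{thm}

The group $\mathrm{Mod}(A)$ preserves the conjugacy class of each edge group in the JSJ decomposition of $A$, and these edge groups are infinite and virtually cyclic. If there are no edges, then either $\mathrm{Mod}(A)$ is inner or $A$ is virtually a closed surface group. So, unless $A$ is virtually a closed surface group, it has an element of infinite order whose conjugacy class has a finite $\mathrm{Mod}(A)$-orbit.

\begin{defn} A {\bf VH complex} is a square complex whose edges are labelled vertical or horizontal, alternately around each square. It is {\bf nonpositively curved} if no two corners of squares are attached along the same pair of half-edges. A map from part of the standard square tiling of the plane to a VH complex is {\bf unfolded} if it takes squares to squares, preserves the labels, and folds no two adjacent squares onto each other. A {\bf torus} of area $mn$ is an unfolded map of the whole plane that is invariant under $m\Z\times n\Z$.
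\end{defn}

Let $X$ be a compact connected nonpositively curved VH complex. Cutting along the vertical midlines of its squares splits $\pi_1X$ as a finite graph of finitely generated free groups. Unfolded rectangles lift to isometrically embedded rectangles in the CAT(0) universal cover, so $\pi_1X$ is not hyperbolic if there are unfolded $n\times n$ squares for all $n$. If $X$ has no torus, then $\pi_1X$ contains no $\Z^2$ by the flat torus theorem \cite[II.7.1]{BH}. In that case $\pi_1X$ shares the following property with torsion-free hyperbolic groups:
\begin{equation}\label{P}\tag{$\dagger$}
\text{if } u,c\neq1,\ mn\ne0 \text{ and } uc^mu^{-1}=c^n, \text{ then $u$ and $c$ have a common nontrivial power.}
\end{equation}
Indeed, translation lengths give $|m|=|n|$, so $\langle u^2,c^m\rangle$ is abelian and hence cyclic. Property~\eqref{P} excludes all Baumslag-Solitar subgroups.

\section{Nonsurjective Endomorphisms are Relative Immersions}\label{immersions}

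In this section $G$ is a free product of $r\ge2$ groups, each infinite cyclic or a closed hyperbolic surface group. The endomorphism $\phi$ is injective and not surjective, and \emph{no $H_n=\phi^n(G)$ lies in a proper free factor}.

A {\bf free splitting} is a minimal $G$-tree, not a point, with trivial edge stabilizers. Its vertex groups are proper free factors. An $H_n$-invariant subtree of a free splitting meets every $G$-orbit of edges; otherwise, collapsing all orbits but a missed one would make $H_n$ elliptic. The comparison of long and short edges in the next proof is adapted from \cite{Mut21}.

\begin{prop}\label{imm} There is a free splitting $T$ and an injective $\phi$-equivariant map $f:T\to T$ taking vertices to vertices, such that either $f$ is simplicial or $|f^n(e)|\to\infty$ for every edge $e$.
\end{prop}
\begin{proof}
Start with a free splitting whose nontrivial vertex groups are the conjugates of the surface factors. Regard the minimal subtree of $H_k$ as a $G$-tree via $\phi^k$. As $\phi$ maps surface factors into conjugates of surface factors, the vertex groups of these trees form an increasing chain of free factor systems, which stabilizes. Let $T$ be the tree for a large $k$. Then $g$ is elliptic in $T$ if and only if $\phi(g)$ is, and $\phi^k$ maps each nontrivial vertex group into a conjugate of a surface factor. Let $T_j\subset T$ be the minimal subtree of $H_j$. Via $\phi^j$, it is a free splitting with the same elliptic elements as $T$.

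\emph{The graphs $T_j/H_j$ have unbounded size.} The map $T_{j+1}/H_{j+1}\to T_j/H_j$ is onto by the remark before the proposition. If the sizes are bounded, it is bijective on edges for large $j$. The Betti number and the number of vertices with nontrivial group depend only on the set of elliptic elements. So the map is a graph isomorphism, and $\phi$ permutes the conjugacy classes of nontrivial vertex groups, in the sense of mapping each into the next.

For such a group $A$ and a suitable $p\ge k$, we get $\phi^p(A)\le S\le A'$, where $A'$ is a conjugate of $A$ and $S$ is a conjugate of a surface factor. Thus $A$ embeds in a closed surface group and contains one, so it is a closed surface group and is co-Hopfian. Hence $\phi$ maps vertex groups onto vertex groups. The map above is therefore an isomorphism of graphs of groups, and $H_{j+1}=H_j$. This contradicts nonsurjectivity.

\emph{Collapsing short edges.} Since $T$ and $T_1$ have the same elliptic subgroups, there is a $\phi$-equivariant quasi-isometric embedding $f_0:T\to T$, say $K$-Lipschitz with $K\ge1$. By the Morse lemma, there is $C$ such that $f_0$ maps each geodesic within $C$ of the geodesic joining the images of its endpoints, and the centre of three ends within $C$ of the centre of their images. It maps ends of $T_j$ to ends of $T_{j+1}\subset T_j$. So for every $j$ and every branch point $v$ of $T_j$, there is a branch point $\hat v$ of $T_j$ within $C$ of $f_0(v)$.

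Call a segment between consecutive branch points a natural edge. The number of $H_j$-orbits of natural edges of $T_j$ is bounded, and their lengths are not. So for some $j$ and $L\ge C$, every natural edge is \emph{short} (length at most $L$) or \emph{long} (length above $(K+2)L$), and some are long. Collapse the short ones, take the long ones as edges, and call the resulting free splitting $T$.

The ends of a short edge go under $v\mapsto\hat v$ to points within $(K+2)L$ of each other. So $v\mapsto\hat v$ induces a well-defined $\phi$-equivariant map $f$ on the vertices of $T$. If $v\in[u,w]$, then $\hat v$ is within $3C$ of $[\hat u,\hat w]$, hence joined to it by short edges. Thus $f$ preserves betweenness. Extend $f$ linearly and collapse the edges that some iterate sends to a point. Some edges remain, as no $H_n$ is elliptic, and now $f$ is injective.

Call $e$ bounded if $|f^n(e)|$ is bounded. As long as there are both bounded and unbounded edges, collapse the bounded ones; the induced map is still injective. If all edges end up bounded, then for large $n$ every edge of $f^n(T)$ maps to a single edge. Since $f^n(T)$ meets every orbit of edges, $f$ is simplicial.
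\end{proof}

\section{Mapping Tori without Baumslag-Solitar Subgroups are Hyperbolic}\label{hyperbolic}

The first lemma is a version of the stability of pullbacks in \cite{Mut21}.

\begin{lem}\label{overlap} Let $f$ be as in Proposition~\ref{imm}, with $|f(e)|\ge2$ for all edges, and put $T_n=f^n(T)$. If $G*_\phi$ has no Baumslag-Solitar subgroups, then there are $n,D$ such that $T_n\cap gT_n$ has diameter at most $D$ for all $g\in G\setminus H_1$.
\end{lem}
\begin{proof}
Let $E$ be the number of orbits of oriented edges of $T$. Suppose $T_n\cap gT_n$ has a branch point. An edge of the intersection at that point is the first edge of both $f^n(e_1)$ and $gf^n(e_2)$, for some $e_1,e_2$. As edge stabilizers are trivial, the orbits of $e_1,e_2$ determine $H_ngH_n$. So at most $E^2$ double cosets have this property.

If for every $m$ some $g_m\notin H_1$ gave a branch point in $T_m\cap g_mT_m$, then the elements $\phi^j(g_{n-j})\in H_j\setminus H_{j+1}$, $0\le j<n$, would give $n$ such double cosets. Hence, for some $m$, no $T_m\cap gT_m$ with $g\notin H_1$ has a branch point. Only finitely many double cosets give an intersection containing an edge, so these intersections include only finitely many $G$-orbits of lines.

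Suppose the lemma fails, and let $n\ge m$. A sufficiently long segment in $T_n\cap gT_n$ contains two coherently oriented edges in the same $H_n$-orbit and the same $gH_ng^{-1}$-orbit. The element taking one to the other is loxodromic and lies in both groups. Its axis lies in $T_n$ and equals $T_m\cap gT_m$. So one axis $\Lambda$, with stabilizer $\langle c\rangle$, has a translate in $T_n$ for infinitely many $n$.

A line in $T_n$ contains the $f^n$-image of an edge. We may therefore choose an edge $e$ and large $n<n+p$ with $f^n(e)\subset h\Lambda$ and $f^{n+p}(e)\subset h'\Lambda$, where $f^n(e)$ is longer than four periods of $c$. Then $f^{n+p}(e)$ lies in the axes of $\phi^p(hch^{-1})$ and $h'ch'^{-1}$, and contains at least three periods of each. A commutator of these two elements fixes an edge, so they commute and have the same axis. Thus $\phi^p(c)$ is conjugate to a power of $c$, contradicting Lemma~\ref{basic}(3).
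\end{proof}

\begin{prop}\label{freeprod} Let $G$ be a free product of $r\ge0$ infinite cyclic and closed hyperbolic surface groups, and let $\phi$ be injective. If $M=G*_\phi$ has no Baumslag-Solitar subgroups, then it is hyperbolic.
\end{prop}
\begin{proof}
We induct on $r$. Surjective $\phi$ are covered by Theorem~\ref{quoted}(1). This includes $r\le1$, by the co-Hopf property and Lemma~\ref{basic}(3). If some $\phi^n(G)$ lies in a proper free factor, use Lemma~\ref{basic} and induction. Otherwise take $T,f$ from Proposition~\ref{imm}. Passing to a power, $f$ is simplicial or $2\le|f(e)|\le K$ for all $e$.

The forest $M\times_GT$ has one copy $T_b$ of $T$ for each vertex $b=mG$ of the Bass-Serre tree of $M$. The formula $(m,x)\mapsto(mt,f(x))$ embeds $T_b$ in $T_{b^+}$, where $b^+=mtG$, and the arrows $b\to b^+$ are the edges of the Bass-Serre tree. Gluing in a {\bf strip} $T_b\times[0,1]$ for each arrow gives a simply connected complex.

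The segments $\{v\}\times[0,1]$, for vertices $v$, form disjoint {\bf vertical trees}, each meeting each $T_b$ at most once. The stabilizer of a vertical tree is the mapping torus of an injective endomorphism of a vertex group $G_v$, where the orbit of $v$ is periodic under $f$. It is hyperbolic by induction.

If $f$ is simplicial, collapsing the intervals $[0,1]$ gives an $M$-tree with these vertex stabilizers. Its edge stabilizers inject into $\Z$ under the $t$-exponent, so Theorem~\ref{quoted}(2) applies.

In the other case, collapse the vertical trees to get a simply connected complex $Y$ with trivial edge stabilizers. Each face has a {\bf bottom} edge $e$ and a {\bf top} path $f(e)$, and each edge is the bottom of exactly one face. By Theorem~\ref{quoted}(3), it suffices to bound linearly the area $a$ of a minimal disc diagram for an embedded loop of length $\ell$.

By minimality, no edge of the diagram is the bottom of two faces. Call an edge a {\bf peak} if it lies in the tops of two faces. These faces come from different strips, again by minimality. If there are $p$ peaks, counting top edges gives $2a\le a+2p+\ell$. So it is enough to bound $p$.

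A {\bf top corner} is a corner of a face between two top edges; let $j(x)$ be their number at the vertex $x$. Going around $x$ from one top corner to the next, the faces climb through successive strips, cross exactly one peak, and descend. So an interior vertex meets $j(x)$ peaks, and a boundary vertex meets at most $j(x)+1$.

At an interior vertex, $j(x)=0$ is impossible because the faces cannot climb forever. Otherwise, consider two consecutive top corners and the rays of arrows starting with their strips. The peak between them lies in the tree $T_b$ where these rays merge from different arrows. This rules out $j(x)=1$. If $j(x)=2$, call $x$ {\bf flat}. Then both peaks at $x$ lie in the same $T_b$, where they form a geodesic, being the image of a top corner under an iterate of $f$. On each side of this geodesic, the faces at $x$ come in pairs from the same strip until the top corner is reached.

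A face with $k$ sides has $k-2$ top corners, so Euler's formula gives
\[\sum_{x\text{ interior}}(j(x)-2)+\sum_{x\text{ boundary}}j(x)=\ell-2.\]
The peaks form arcs whose inner vertices are flat and whose ends are not; there are no closed curves, as $T_b$ is a tree. The displayed formula bounds the number of ends by $4\ell$. It remains to bound the length of an arc $\gamma$, which maps to a geodesic in some $T_b$.

On one side of $\gamma$, the adjacent faces lie in one strip. Discard the first and the last. The bottoms of the others form a path $\gamma_1$ through flat vertices, and $f(\gamma_1)$ is $\gamma$ with at most $K$ edges removed from each end. The faces beyond $\gamma_1$ have it in their tops and again lie in one strip, so we may repeat. Take $n,D$ from Lemma~\ref{overlap}. After $n$ steps on both sides, we find that $\gamma$, less $nK^n$ edges at each end, lies in $gT_n\cap g'T_n$. Here $g^{-1}g'\notin H_1$, because the two strips along $\gamma$ differ. Hence $|\gamma|\le D+2nK^n$.
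\end{proof}

The remaining reduction follows the one for automorphisms in \cite[\S5]{DKM}, with Theorem~\ref{sela} in place of the invariance of the JSJ decomposition.

\begin{thm}\label{one} Let $\phi$ be any endomorphism of a hyperbolic group $G$. The mapping torus $G*_\phi$ is hyperbolic if and only if it has no Baumslag-Solitar subgroups.
\end{thm}
\begin{proof}
Assume there are no such subgroups. By Theorem~\ref{sela}(1), $\phi$ is injective on $H=\phi^n(G)$ for some $n$. Since $\ker\phi^n$ dies in the mapping torus, $G*_\phi\cong H*_\phi$. The finitely generated group $H$ has finite subgroups of bounded order, so it is a finite graph of finite and one-ended groups with finite edge groups \cite{Lin}. Each one-ended vertex group is mapped by $\phi$ into a conjugate of one.

Suppose $\psi(A)\le A$ for a one-ended vertex group $A$, where $\psi$ is $\phi^p$ followed by an inner automorphism of $H$. If $A$ is not virtually a closed surface group, apply Theorem~\ref{sela}(2) and the remark after it to the embeddings $\psi^i|_A$. We get $a\in A$ of infinite order such that the $\psi^i(a)$ lie in finitely many conjugacy classes of $G$. Then some $c=\psi^i(a)$ is conjugate in $G$ to $\phi^{p'}(c)$ with $p'\ge1$. As $c$ has infinite order in $G*_\phi$, this gives a $\Z^2$, a contradiction.

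So $A$ is virtually a closed surface group. Every other one-ended vertex group embeds in such an $A$, necessarily with finite index. Thus $H$ is residually finite with finitely many conjugacy classes of finite subgroups. For large $k$, the intersection $K$ of its subgroups of index at most $k$ is torsion-free, hence a free product of surface groups and cyclic groups. Moreover $\phi(K)\le K$. Now apply Proposition~\ref{freeprod} and Lemma~\ref{basic}(2).
\end{proof}

\section{A Square Complex that Simulates Itself}\label{complex}

We describe square complexes by variables and equations laid out in the plane. A first layout $\Lambda_0$ simulates any complex in a certain class, at a larger scale. Cutting holes in $\Lambda_0$ gives a layout $\Lambda$ whose complex belongs to that class. We then make it the complex being simulated.

\subsection{Layouts}

Let $\mathcal Z=(10\Z)^2$; {\bf periodic} means $\mathcal Z$-invariant with finitely many orbits. The {\bf big lines} $x\in10\Z$ and $y\in10\Z$ cut the plane into big vertices, edges and squares. A {\bf grid} is a periodic family of horizontal and vertical lines that includes the big lines. Its {\bf cells} are its vertices, open edges, and open rectangles, which we call squares. Let $R=\Z/q$ and $\Theta:R^3\to R$; both are chosen at the end.

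\begin{defn} A {\bf layout} $\Lambda$ consists of a grid and periodic families of {\bf variables} and {\bf equations}. Each has a {\bf domain}, a bounded open union of cells. An equation has the form $z=\Theta(a_1,a_2,a_3)$, where $z$ is a variable and each $a_i$ is a variable or a constant in $R$. Its domain lies in the domains of its variables. A variable $z$ is {\bf known} on the subsets of its domain $D(z)$.

For a cell $c$, let $X_c$ be the set of assignments of values in $R$ to the variables known on $c$ that satisfy the equations whose domains contain $c$. Since domains are open, an assignment on $c$ restricts to one on each face of $c$. The compact VH complex $X(\Lambda)$ has one cell for each $\mathcal Z$-orbit of pairs $(c,\xi)$ with $\xi\in X_c$, attached by restriction.
\end{defn}

A {\bf patch} is an $n\times n$ array of squares of $X(\Lambda)$ in which right sides match left sides and tops match bottoms; patches are unfolded. A torus in $X(\Lambda)$ lies over a map $(\alpha,\beta):\mathbb R^2\to\mathbb R^2$, where $\alpha$ and $\beta$ are walks along the two axes of the grid. We say it {\bf turns} along a line where $\alpha$ or $\beta$ reverses direction. Because a torus is unfolded, we have:
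\begin{enumerate}
\item[(T)] At each edge of a turning line, the two adjacent squares are distinct elements of one $X_Q$. They differ in a variable that is known on $Q$ but not on the side of $Q$ below that edge.
\end{enumerate}

A {\bf table} is a function $g:R^2\to R$. Each table we use will receive a number $[g]\in R$, and we shall arrange that $\Theta([g],a,b)=g(a,b)$. Addition and subtraction are among these tables. Thus $z=g(a,b)$, $z=z'$ and $z=0$ are all admissible equations.

A {\bf circuit} is a finite sequence of gates, each applying a table or $\Theta$ to inputs and earlier outputs. Its {\bf shape} is obtained by leaving the tables blank.

A function $R^k\to R$ is {\bf elementary} if, for each value $P$ of the first coordinate, it equals $\Theta(a_1,a_2,a_3)$, where each $a_i$ is a constant or a coordinate, chosen according to $P$. A map to $R^l$ is elementary if its coordinates are.

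\begin{lem}\label{circuit} All elementary functions on $R^k$ are computed by circuits of one shape, which depends only on $k$. The tables depend on the choices $a_i(P)$ but not on $\Theta$.
\end{lem}
\begin{proof} Write the input as $(u_1,\dots,u_k)$ with $u_1=P$. Then $a_i=\sum_jg_{ij}(P,u_j)$, where $g_{ij}(P,u)=u$ if $a_i(P)$ is the $j$th coordinate, $g_{i1}(P,u)=a_i(P)$ if this is a constant, and $g_{ij}(P,u)=0$ otherwise. Finish with one $\Theta$ gate.
\end{proof}

Put $s=176$. Suppose at most $s$ variables are known on any cell, and number the orbits of cells by elements of $R$. The {\bf code} of $(c,\xi)$ is the tuple in $R^{s+1}$ consisting of the number of $c$ and then the values of $\xi$, in a fixed order and padded with zeros.

\begin{defn}\label{good} A layout is {\bf good} if each cell has at most $s$ known variables and at most $10$ equations, and it has {\bf keys} as follows. To each edge $e$ with an endpoint $v$ we assign, periodically, a key $\kappa(v,e)$, which is a variable known on $e$ or the constant $0$. Let $Q$ be a square with sides $e,e'$ at a corner $v$. Let $e''$ be the side opposite $e$, meeting $e'$ at $v''$. For each choice of the directions of $e$ and $e'$, there must be elementary maps computing
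\begin{enumerate}
\item[(K1)] the code of any $\xi\in X_e$, from the code of $\xi|_v$ and the value of $\kappa(v,e)$;
\item[(K2)] the code of any $\xi\in X_Q$, from the code of $\xi|_{e'}$ and the value of $\kappa(v,e)$;
\item[(K3)] the value of $\kappa(v'',e'')-\kappa(v,e)$ for any $\xi\in X_Q$, from the code of $\xi|_{e'}$.
\end{enumerate}
\end{defn}

By (K2), the complex of a good layout is nonpositively curved. The faces and keys of a cell are elementary functions of its code. A tuple codes a square exactly when its first entry numbers a square, its unused entries vanish, and the equations there hold. These are $s+11$ equalities between elementary functions, so there is a {\bf test} circuit that outputs $0$ exactly on codes of squares. By Lemma~\ref{circuit}, \emph{the circuits for all these maps have shapes that depend only on $s$.}

\subsection{The simulating layout}

We build $\Lambda_0$ from these shapes, leaving the tables blank. Each big cell $m$ gets a tuple $\x_m$ of $s+1$ variables, meant to hold a code. Each big edge $e$ with an endpoint $v$ gets a variable $w(v,e)$, called a {\bf wire}, meant to hold a key. For $v=(0,0)$, $e=[0,10]\times\{0\}$, $e'=\{0\}\times[0,10]$ and $Q=[0,10]^2$, the domains are
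\[\x_v:(-3,3)^2,\quad \x_e:(2,8)\times(-2,2),\quad \x_Q:(1,9)^2,\quad w(v,e):(0,4)\times(-6,6).\]
The other domains, and the constructions below, are obtained from the symmetries of the big grid.

The closed side of a wire's domain that lies on a big line is its {\bf free side}. Move all other sides of all these variables periodically by less than $1/10$, into {\bf general position}: none lies on a big line, and two are collinear only if they are $\mathcal Z$-translates. The rectangles added next are also chosen in general position. Write $N(\sigma)$ for the open $\epsilon$-neighbourhood of $\sigma$ in the maximum norm.

Let $\sigma$ be a point, segment or closed rectangle on which the inputs of a circuit are known. To {\bf install} the circuit around $\sigma$, choose open rectangles $U_1,\dots,U_n\supset\sigma$, one for each gate, with $\overline U_{j+1}\subset U_j$ and with the inputs known on $\overline U_1$. Add a variable $z_j$ with domain $U_j$. For each side $\sigma'$ of $U_j$, impose the $j$th gate's equation for $z_j$ on $N(\sigma')\cap U_j$. The output is $z_n$. We install three kinds of circuit.

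\smallskip
\emph{Guards.} For each variable $z$ and each segment $\sigma\subset\partial D(z)$ in the list below, install around $\sigma$ the circuit computing $z$ from the listed inputs. Impose $z=z_n$ on $N(\sigma)\cap D(z)$.
\[\begin{array}{llll}
z\text{ in}&\sigma&\text{inputs}&\text{map}\\\hline
\x_v,\ w(v,e)&\text{right side, }0\le y\le3/2&\x_e&\text{face or key}\\
\x_v,\ w(v,e)&\text{right side, }y\ge3/2&\x_Q&\text{face or key}\\
w(v,e)&\text{top side, }x\ge5/4&\x_Q&\text{key}\\
\x_e&\text{top side}&\x_Q&\text{face}\\
\x_e&\text{left side}&\x_v,\ w(v,e)&\text{(K1)}\\
\x_Q&\text{bottom side, }5/2\le x\le5&\x_e,\ w(v,e')&\text{(K2)}\\
\x_Q&\text{bottom side, }x\le5/2&\x_v,\ w(v,e),\ w(v,e')&\text{(K1), then (K2)}
\end{array}\]
In each row, the inputs are known on $\sigma$.

\emph{Links.} Let $w=w(v,e)$, let $w''$ be its translate by $(0,10)$, and put $U=D(w)\cap D(w'')\cap\{x<3/2\}$. Install the circuit (K3) around $\overline U$ with input $\x_{e'}$, and call its output $\delta$. Impose $w''=w+\delta$ on $U$.

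\emph{Tests.} Install the test circuit around the centre of $Q$ with input $\x_Q$, and impose $z_n=0$ on $U_n$.

\smallskip
Take $\epsilon$ small and any grid containing all the sides. Call $p\in\partial D(z)$ {\bf guarded} if some equation holds on $D(z)$ near $p$ and expresses $z$ as $\Theta$ of constants and variables known at $p$. Here a link may be read as $w=w''-\delta$. We record three properties.
\begin{enumerate}
\item[(L1)] Every boundary point of a variable's domain is guarded, except on free sides of wires.
\item[(L2)] Each point lies on the boundaries of at most $8$ domains of variables.
\item[(L3)] Each point lies in the domains of at most $10$ equations, and some square lies in none.
\end{enumerate}
For (L1), the guards cover everything except the parts of the wires' boundaries near big lines, and the links cover those. For (L2), sides are shorter than $20$. So on a given line, a point lies on at most two sides, or on at most four free sides if the line is big. For (L3), it follows that a point lies on at most eight of the segments $\sigma,\sigma'$. For small $\epsilon$ the same bound holds for their neighbourhoods, which have small area. The links are disjoint from each other, as are the tests.

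\begin{lem}\label{sim} Let $X$ be the complex of a good layout over $(R,\Theta)$, and fill in the tables of $\Lambda_0$ with those of the circuits for $X$.
\begin{enumerate}
\item A patch in $X$ gives a larger patch in $X(\Lambda_0)$.
\item A torus in $X(\Lambda_0)$ gives a torus of smaller area in $X$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Lay the patch over a closed block of big squares. The tuples and wires whose domains meet the block belong to its big cells. Give them the codes and keys of the corresponding cells of the patch, and give the remaining variables the values computed by the circuits. Every equation whose domain meets the block is then satisfied.

(2) By (T) and (L1), the torus turns only over big lines. The preimages of the big lines therefore cut it into rectangles, each lying bijectively over a closed big square $Q$. Domains meet $Q$ in connected sets, so each variable has a single value on such a rectangle. By the test, $\x_Q$ codes a square of $X$. By the guards with input $\x_Q$, the tuples $\x_e$ code its sides and the wires hold its keys.

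The domain of $\x_e$ crosses $e$, so adjacent rectangles give squares of $X$ that match along the appropriate side. Across a turning line, some wire takes different values by (T) and (L1), so the two squares of $X$ are distinct. We obtain a torus in $X$ with one square for each rectangle.
\end{proof}

\subsection{Forgetting variables}

Far more than $s$ variables are known at some points of $\Lambda_0$. We remedy this by deleting closed rectangles, called {\bf holes}, from their domains. When comparing layouts we use a common grid for their complexes. Forgetting values then gives a map from the old complex to the new one.

\begin{prop}\label{holes} There is a layout $\Lambda$, obtained from $\Lambda_0$ by cutting holes chosen independently of $R$, $\Theta$ and the tables, such that:
\begin{enumerate}
\item a hole of $z$ lies in the original domain of $z$, and is disjoint from the other holes of $z$ and from the closures of the domains of equations containing $z$;
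\item no side of a hole lies on a line of the original grid, and collinear sides of holes are disjoint;
\item at most $s$ variables are known at any point;
\item every torus in $X(\Lambda)$ lifts to a torus in $X(\Lambda_0)$.
\end{enumerate}
\end{prop}
\begin{proof}
We cut holes in rounds. Each round preserves (1) and (2), hence also (L2), and lowers the maximum number of known variables if that exceeds $s$. Call the lines of the current grid {\bf old}, and reparametrize the axes so that they are the lines $x\in4\Z$ and $y\in4\Z$. Tile the plane by the $(4\Z)^2$-translates of the {\bf bricks}
\[A=[-1,1]\times[-2,2],\quad B=[1,3]\times[-1,1],\quad C=[1,2]\times[1,3],\quad C'=[2,3]\times[1,3].\]
A {\bf frame} is a nondegenerate rectangle $I\times J$ each of whose sides either lies on an old line or lies in one side of a single brick, that brick being outside the rectangle.

\begin{claim} All four sides of a frame lie on old lines. \end{claim}

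If both horizontal sides are on old lines, then $J$ contains two multiples of $4$. No side of a brick spans such an interval, so the vertical sides are on old lines too. Otherwise, up to translation, $I\subset[-1,1]$ or $I\subset[1,3]$.
\begin{itemize}
\item If $I\subset[-1,1]$, both ends of $J$ are even. One vertical side lies on $x=\pm1$ in a brick of type $B$, $C$ or $C'$. So $J$ lies between consecutive odd integers, a contradiction.
\item If $I=[1,3]$, the left side lies in a brick of type $A$, so we may assume $J\subset[-2,2]$. The bottom is at height $0$ or $1$ and the top at height $0$ or $-1$, a contradiction.
\item If $I=[1,2]$, the vertical sides lie in bricks of types $A$ and $C'$, so $J=[1,2]$ or $[2,3]$ up to translation. No horizontal side is available over $I$ at height $2$. The case $I=[2,3]$ is symmetric.
\end{itemize}
This proves the claim.

Now enlarge each brick $b$ by $\epsilon_b<1/4$ in all four directions, using distinct amounts for distinct $\mathcal Z$-orbits. The claim still holds: rounding the coordinates of a frame for the enlarged bricks to the nearest integers enlarges it to a frame for the original bricks.

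Each brick meets at most $8$ others, and none of its own $\mathcal Z$-translates. It lies in the open star of an old cell $c(b)$: a vertex for $A$, an edge for $B$, and a square for $C,C'$. This star has at most four squares. By (L3), at most $4\cdot10\cdot4=160$ variables occur in equations whose closed domains meet $b$.

Treat the orbits of bricks in turn. If more than $168$ variables are known on $c(b)$, choose one that is not among these $160$ and has not been chosen for a neighbouring brick, and make $b$ a hole for it. Every point of $b$ loses a variable. If at most $168$ are known on $c(b)$, do nothing; by (L2), at most $176$ are known at any point of $b$. Finally add the sides of the new holes to the grid. After finitely many rounds, (1)--(3) hold.

It remains to prove (4) for one round. Suppose a torus in the new complex turns over a line that is not old. By (T), each edge of the turning line lies over a side of a new hole, with the adjacent squares outside the hole. By (2) it is always the same side. In particular, if $\alpha$ turns in this way then $\beta$ is bounded, so $\beta$ turns as well, and vice versa. Take two consecutive turns of $\alpha$ and two of $\beta$, including the given turn. They bound a frame with a side that is not on an old line, contradicting the claim.

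So the torus turns only over old lines. Each side of a hole crosses at most one old line, so each component of the preimage of a hole is a compact rectangle. The hole's variable $z$ is known on the connected ring of cells surrounding this rectangle and has a single value there. Give $z$ that value on the rectangle. By (1) no equation is affected, and we obtain a periodic lift. It is unfolded because its image is.
\end{proof}

\begin{lem}\label{isgood} The layout $\Lambda$ is good. The choices $a_i(P)$ in its elementary maps can be read off from the domains and the equations as written, without knowing the values of the tables or of $\Theta$.
\end{lem}
\begin{proof}
The numerical bounds are (L3) and Proposition~\ref{holes}(3). By Proposition~\ref{holes}(1), guarded points remain guarded, and the output $\delta$ of a link remains known on the closure of that link's domain.

By symmetry, let $e$ go right from $v$ and $e'$ go up from $v$. If $v$ lies on the right side of a hole of $z$, let $\kappa(v,e)=z$. If $v$ lies on a vertical big line, there are one or two wires known on $e$ but not at $v$; let $\kappa(v,e)$ be one of them. In all other cases let $\kappa(v,e)=0$. By Proposition~\ref{holes}(2), these rules do not conflict.

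For (K1), let $z$ be known on $e$ but not at $v$. If $v$ is a guarded point of $\partial D(z)$, the guarding equation computes $z$ from $\xi|_v$. If $v$ lies in a hole of $z$, then it is on the right side of the hole and $z$ is the key. Otherwise $z$ is a wire whose free side is vertical and contains $v$. Then $z$ is the key, or the link gives $z=\kappa(v,e)\pm\delta$ with $\delta$ known at $v$. The same three cases, for $z$ known on $Q$ but not on $e'$, prove (K2).

For (K3), if $e'$ lies on the right side of a hole, the two keys are the same variable. If $e'$ lies on a big line, they are the same wire or two wires linked on $Q$, so their difference is $0$ or $\pm\delta$. Otherwise each key is $0$ or belongs to a hole with a corner at an end of $e'$, and it is then known on $e'$.

In every case the answer is a single application of $\Theta$, and which case occurs depends only on the position of the cell.
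\end{proof}

\subsection{The fixed point}

\begin{thm}\label{square} There is a compact connected nonpositively curved VH square complex whose fundamental group is not hyperbolic and has no Baumslag-Solitar subgroups. In particular, its universal cover contains a flat plane but no periodic one.
\end{thm}
\begin{proof}
We make the choices in the following order.
\begin{enumerate}
\item The constant $s$ fixes the shapes of the circuits. These fix the domains of $\Lambda_0$ and $\Lambda$, and the keys.
\item Choose $q$ large enough to number the orbits of cells of $\Lambda$. Also give distinct numbers $[g]\in R$ to addition, subtraction, and each orbit of blank tables. Every equation of $\Lambda$ is now written down.
\item By Lemmas~\ref{isgood} and~\ref{circuit}, this information determines the tables of the circuits for $X(\Lambda)$. Fill in the blanks with them.
\item Define $\Theta([g],a,b)=g(a,b)$ for each numbered table, and let $\Theta$ be $0$ elsewhere.
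\end{enumerate}
Then $X=X(\Lambda)$ is the complex of a good layout, so it is nonpositively curved, and Lemma~\ref{sim} applies to it.

By (L3), $X$ has a square. By Lemma~\ref{sim}(1), a patch in $X$ gives a larger patch in $X(\Lambda_0)$, and forgetting values maps this to a patch in $X$. So some component of $X$ has arbitrarily large patches, and its fundamental group is not hyperbolic. Its universal cover contains a flat plane by compactness.

A torus in $X$ lifts to $X(\Lambda_0)$ by Proposition~\ref{holes}(4), and then gives a torus of smaller area in $X$ by Lemma~\ref{sim}(2). Hence $X$ has no torus, and the fundamental group of each component satisfies~\eqref{P}.
\end{proof}

\section{Hyperbolization Fails for Two Endomorphisms}\label{fails}

\begin{thm}\label{two} There are finitely generated free groups $A$, $B$ with the following properties.
\begin{enumerate}
\item Some HNN extension of $B$ over a finitely generated subgroup is not hyperbolic and has no Baumslag-Solitar subgroups.
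\item There are irreducible nonsurjective endomorphisms $\phi_1,\phi_2$ of $A$ such that
\[N=\langle A,t_1,t_2\mid t_i^{-1}xt_i=\phi_i(x),\ x\in A,\ i=1,2\rangle\]
is not hyperbolic and has no Baumslag-Solitar subgroups.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $X$ be the connected complex of Theorem~\ref{square}. Write $\pi_1X$ as a graph of free groups with edge groups $E_j$ and edge maps $\iota_{j1},\iota_{j2}$, and let $V$ be the free product of its vertex groups. Put $A=(*_jE_j)*\langle z\rangle$ and $B=V*F(s_{j1},s_{j2},z_1,z_2)$. Define embeddings $\iota_1,\iota_2:A\to B$ by
\[\iota_i(x)=s_{ji}\,\iota_{ji}(x)\,s_{ji}^{-1}\quad(x\in E_j),\qquad\iota_i(z)=z_i.\]
Let $P=\langle B,t\mid t^{-1}\iota_1(x)t=\iota_2(x),\ x\in A\rangle$. Replacing the generators $s_{j2}$ by $s_{j1}^{-1}ts_{j2}$ and eliminating $z_2$ shows that $P$ is the free product of $\pi_1X$ and a free group. This is the fundamental group of $X$ with circles attached, so $P$ is not hyperbolic and satisfies~\eqref{P}.

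(2) Say $x\in A$ {\bf fills} if it lies in no proper free factor. We first note:
\begin{equation}\label{mal}\tag{$\ddagger$}
\text{if $x$ fills and }\iota_i(x)\in g\,\iota_k(A)\,g^{-1},\text{ then }i=k\text{ and }g\in\iota_i(A).
\end{equation}
To see this, let $B$ act on the tree dual to the rose with vertex group $V$ and one petal for each new letter. The group $\iota_i(A)$ preserves a subtree that uses only the letters $s_{ji},z_i$, with one $\iota_i(A)$-orbit of edges for each letter. Distinct translates of these two subtrees share no edge, and $\iota_i(x)$ is loxodromic.

Choose an embedding $\theta:B\to A$ whose image is malnormal and whose nontrivial values all fill. A generic tuple of long words will do. It freely generates a malnormal subgroup \cite{Jit}, and in cyclically reduced products the uncancelled middle of each word contains every reduced two-letter word. Such products have complete Whitehead graphs, so they fill \cite{Sta}.

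Put $\phi_i=\theta\iota_i$. Any nonempty composition of $\phi_1$ and $\phi_2$ is injective and takes nontrivial elements to filling elements. It is therefore irreducible and nonsurjective.

The group $N$ splits as a graph of free groups with vertex groups $A$ and $B$. Two edges $\varepsilon_1,\varepsilon_2$ go from $A$ to $B$, given by $\iota_1,\iota_2$, and one edge $\varepsilon_0$ goes from $B$ to $A$, given by $\theta$. Each edge group equals its initial vertex group. The subgraph $\varepsilon_1\cup\varepsilon_2$ carries $P$, so $N$ is not hyperbolic by Theorem~\ref{quoted}(4).

Suppose a nontrivial element fixes a geodesic in the Bass-Serre tree that crosses an $\varepsilon_0$-edge forwards. By malnormality, the next edge is $\varepsilon_1$ or $\varepsilon_2$, crossed forwards. By~\eqref{mal}, the edge after that is $\varepsilon_0$, crossed forwards. Inductively, the rest of the geodesic runs forwards.

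Now suppose $N$ contains a Baumslag-Solitar group. Then $uc^mu^{-1}=c^n$ for some $u,c\ne1$ with no common nontrivial power. We may assume $c$ is elliptic. Indeed, if it is not, then $|m|=|n|$ and $\langle u^2,c^m\rangle\cong\Z^2$ translates along the axis of $c$, so we can use a basis of this $\Z^2$ with one elliptic element. If $c$ fixes $x$, then for each $j$ some power of $c$ fixes all of $u^{-j}x,\dots,u^jx$. There are three cases.
\begin{itemize}
\item If $u$ is elliptic, it shares a fixed point with a power of $c$, so both lie in a free group.
\item If $u$ is loxodromic, every finite part of its axis is fixed by a power of $c$. If the axis has no $\varepsilon_0$-edge, then $u$ and a power of $c$ lie in a conjugate of $P$.
\item If the axis has an $\varepsilon_0$-edge, it is coherently oriented by the previous paragraph. After conjugation, $u$ and a power of $c$ lie in some $\langle A,t_{i_1}\cdots t_{i_k}\rangle$. This is the mapping torus of a composition of the $\phi_i$, and it is hyperbolic by Theorem~\ref{quoted}(5).
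\end{itemize}
Each case contradicts~\eqref{P}.
\end{proof}

\end{document}
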